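\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\Ht}{\widetilde{\mathcal{H}}}
\newcommand{\Jt}{\widetilde{J}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cc}{cc}
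\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Mant}{Mant}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\BC}{BC}

\title{On the Weil group action on the cohomology of local shtuka spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the trace of an arbitrary Frobenius element on the cohomology of the moduli spaces of local shtukas, for every connected reductive $p$-adic group, every pair $(b,\mu)$ and every level. The answer is given by the twisted orbital integrals of a Fargues--Scholze excursion operator over an unramified extension. The proof is local, and rests on a Shintani descent theorem for the stack of $G$-bundles on the Fargues--Fontaine curve. We also show that these twisted orbital integrals vanish at elements whose norm has no rational representative.
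\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the action of the Weil group on the $\ell$-adic cohomology of the local shtuka spaces of \cite{SW20}, which include all local Shimura varieties. For basic $b$, Hansen, Kaletha and Weinstein \cite{HKW} computed the character of this cohomology at elliptic elements for every reductive group, but only after forgetting the Weil group. The problem of computing the Weil group action has been solved for various classical groups, by means of global Shimura varieties. Here we give a formula for it that holds for all groups and all $b$, at every element that is compact modulo the center. No form of the local Langlands correspondence is assumed.

\subsection{Main results}
Let $F$ be a finite extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$, and let $G$ be a connected reductive group over $F$. Let $b\in G(\breve F)$, with $\sigma$-centralizer $G_b$. Let $\mu$ be a conjugacy class of cocharacters of $G$, not necessarily minuscule, with field of definition $E$. Put $d=\langle 2\rho_G,\mu\rangle$, and let $r_\mu$ be the associated representation of $\widehat G\rtimes W_E$. Fix a prime $\ell\ne p$. For a finite length $\Ql$-representation $\rho$ of $G_b(F)$, consider
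\[
R\Gamma(G,b,\mu)[\rho]=\varinjlim_K R\mathrm{Hom}_{G_b(F)}\big(R\Gamma_c(\Sht_{G,b,\mu,K},\cS_\mu),\rho\big),
\]
where $\cS_\mu$ is the Satake sheaf. By \cite[\S IX.3]{FS} its cohomology has finite length. Its Euler characteristic is a virtual representation $\Mant_{b,\mu}(\rho)$ of $G(F)\times W_E$.

Fix $r\geq1$ and an element $\tau\in W_E$ inducing the geometric Frobenius of $\mathbb{F}_{q^r}$. The traces of such elements, for varying $r$, determine a virtual representation of $W_E$. Let $F_r/F$ be the unramified extension of degree $r$.

By a \emph{commuting pair} we mean a pair of commuting elements $\Psi\in G(\breve F)\sigma$ and $\Phi\in G(\breve F)\sigma^r$ of $G(\breve F)\rtimes\langle\sigma\rangle$. Its \emph{norm} is
\[\ga=\Psi^r\Phi^{-1}\in G(\breve F).\]
If $\Phi$ is basic, its centralizer $J_\Phi\subset G(\breve F)$ is the group of $F_r$-points of an inner form of $G_{F_r}$. The set $\Jt_\Phi$ of all $\Psi$ commuting with $\Phi$ is then either empty or a coset of $J_\Phi$. We put
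\[\Ht=\bigoplus_\Phi C_c^\infty(\Jt_\Phi),\]
where $\Phi$ runs over representatives of the basic classes. The main example is $\Phi=\sigma^r$. There $\Jt_\Phi=G(F_r)\sigma$, and the norm of $\delta\sigma$ is $\delta\sigma(\delta)\cdots\sigma^{r-1}(\delta)$.

\begin{defn}\label{def:transfer}
A function $f\in C_c^\infty(G_b(F))$ is a \emph{$b$-transfer} of $\tilde f\in\Ht$ if the following holds for every $\ga\in G_b(F)$ that is strongly regular semisimple in $G$. If the pair $(b\sigma,\ga^{-1}(b\sigma)^r)$ is conjugate to a pair $(\Psi,\Phi)$ with $\Phi$ basic, then
\[O_\ga(f)=TO_\Psi(\tilde f),\]
with the same measure on the two centralizers. Otherwise $O_\ga(f)=0$. We call $\tilde h\in\Ht$ a \emph{lift} of $h\in C_c^\infty(G(F))$ if $\tilde h$ is supported on conjugates of $\sigma$ and $h$ is a $1$-transfer of $\tilde h$.
\end{defn}

Transfers always exist, and $h$ has a lift whenever it is supported on elements that are compact modulo the center (Corollary \ref{cor:transfer}). For instance, let $\mathcal G$ be a smooth affine $\cO_F$-model of $G$ with connected fibers. By \cite{Ko86a}, the idempotent of $\mathcal G(\cO_{F_r})$, translated by $\sigma$, lifts the idempotent of $\mathcal G(\cO_F)$.

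Fargues and Scholze \cite{FS} attach to each irreducible representation $\Pi$ of $J_\Phi$ a semisimple parameter $\varphi_\Pi$ on $W_{F_r}$. Their construction gives an element $z_\tau$ of the Bernstein center of $J_\Phi$ that acts on $\Pi$ by the scalar
\[\tr\big(r_\mu\circ\varphi_\Pi(\tau)\big).\]
It acts on $\Ht$ by convolution. Our main result is the following.

\begin{thm}\label{thm:main}
Let $h\in C_c^\infty(G(F))$ be supported on elements that are compact modulo the center. Let $\tilde h$ be a lift of $h$, and let $f_b$ be a $b$-transfer of $z_\tau*\tilde h$. Then for every finite length representation $\rho$ of $G_b(F)$,
\[\tr\big(\tau\times h\mid\Mant_{b,\mu}(\rho)\big)=(-1)^d\tr\rho(f_b).\]
\end{thm}

There is no restriction on $G$, $b$, $\mu$, $\rho$ or $p$. The theorem determines the virtual $W_E$-representation $\Mant_{b,\mu}(\rho)^K$ for every compact open $K$. It also determines the character of $\Mant_{b,\mu}(\rho)$, including the Weil group, on the whole elliptic set.

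The function $z_\tau*\tilde h$ is the one predicted for Shimura varieties by the test function conjecture of Haines and Kottwitz \cite{Ha14}, and Theorem \ref{thm:main} is the counterpart of that conjecture for local shtukas. At arbitrary level, results of this shape were obtained by global methods for Weil restrictions of general linear groups in \cite{SS13}, and for their inner forms in \cite{CH25}. On the side of Rapoport--Zink spaces, the closest results are the averaging formula of Shin \cite{Shi12} in the EL case and its conditional extension to the PEL case by Bertoloni Meli \cite{BM21}. See also \cite{HT01,Far04}, and see \cite{DHKZ} for the comparison of $\varphi_\Pi$ with the classical parameters. For general groups, the formula of \cite{HKW} has been used to prove stability results in \cite{Fu25,Han26}.

The theorem turns twisted character identities into formulas for the cohomology.

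\begin{cor}\label{cor:averaging}
For each $b\in B(G)$ let $\xi_b$ be a finite $\Ql$-linear combination of irreducible representations of $G_b(F)$. Define a distribution on $\Ht$ by $\tilde\xi(\tilde f)=\sum_b\tr\xi_b(f_b)$, where $f_b$ is a $b$-transfer of $\tilde f$. Suppose that on every $\Jt_\Phi$ it is a linear combination of twisted characters of irreducible representations with the same Fargues--Scholze parameter $\varphi'$. Then for $h$ as above,
\[\sum_{b\in B(G)}\tr\big(\tau\times h\mid\Mant_{b,\mu}(\xi_b)\big)=(-1)^d\tr\big(r_\mu\circ\varphi'(\tau)\big)\,\tr\xi_1(h).\]
\end{cor}

We stress what is not proved here. The Kottwitz conjecture, as stated in \cite{HKW}, expresses the answer through the refined local Langlands correspondence. To reach that form from Corollary \ref{cor:averaging} one still needs the endoscopic character identities for unramified base change and their compatibility with \cite{FS}. We also do not treat elements of $G(F)$ that are not compact modulo the center.

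Our second result restricts the conjugacy classes that contribute to Theorem \ref{thm:main} when $G$ is not quasi-split.

\begin{thm}\label{thm:vanishing}
Let $\tilde h\in C_c^\infty(\Jt_\Phi)$ be supported on conjugates of $\sigma$, and let $z$ be any element of the Bernstein center of $J_\Phi$. Suppose that the norm of $\Psi\in\Jt_\Phi$ is semisimple and is not geometrically conjugate to an element of $G(F)$. Then $TO_\Psi(z*\tilde h)=0$.
\end{thm}

Rapoport conjectured such a vanishing for test functions of parahoric level \cite[Conj.~5.7]{Rap90}. For inner forms of products of Weil restrictions of general linear groups, and $z$ in the stable Bernstein center, it is due to Chi and Haines \cite[\S2]{CH25}. We take from them the idea of proving that the vanishing passes from $\tilde h$ to $z*\tilde h$.

\subsection{Strategy of proof}
Commuting pairs go back to Kottwitz \cite{Ko86a}. They are the points of a stack $\cZ$ with two descriptions. It is the inertia stack of $\Bun_G$, and it is the stack of $\sigma$-fixed points of $\Bun_{G_{F_r}}$. Accordingly $H^0_c(\cZ)$ carries two operators. One is induced by the Hecke functor for $F$ together with its automorphism $\tau$. The other is the excursion operator $z_\tau$ for $F_r$. We prove that they agree up to the sign $(-1)^d$ (Theorem \ref{thm:descent}).

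Each operator is computed on a stack of commuting pairs with two legs. On the first stack the poles are carried by $\Phi$, and on the second by $\Psi$. One passes from one to the other by modifying the bundle by powers of the norm $\ga$. This modification depends on lifts of the legs to the cover $Y$ of the curve. The element $\tau$ changes one lift, and the resulting discrepancy is exactly the cyclic rotation that distinguishes a Hecke operator from an excursion operator.

This is a relative of the ``$S=T$'' theorem of V.~Lafforgue \cite{Laf18}, and of the description of Frobenius on Deligne--Lusztig varieties by Shintani descent \cite{DM85}. No integral model is used, which is why the level can be arbitrary.

It remains to compute local terms on the non-basic strata. For this we adapt the principle of Varshavsky \cite{Var07} that the local terms of a contracting correspondence are the naive ones.

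\subsection{Organization of the article}
In \S\ref{sec:prep} we study commuting pairs, construct transfers and prove Theorem \ref{thm:vanishing}. In \S\ref{sec:local} we compute the local terms. In \S\ref{sec:descent} we prove Shintani descent for excursion operators, and in \S\ref{sec:proof} we deduce Theorem \ref{thm:main} and its corollary.

\subsection{Notations}
We write $k=\overline{\mathbb F}_q$, $\varpi$ for a uniformizer of $F$, and $C$ for a completed algebraic closure of $\breve F$. All v-stacks are over $*=\Spd k$. We fix $\sqrt q\in\Ql$, and we let $\La$ be a finite quotient of the ring of integers of a finite extension of $\mathbb Q_\ell(\sqrt q)$. We write $D(X)=D_{\mathrm{\acute et}}(X,\La)$. All functors are derived, and for stacks we use the formalism of \cite{GHW}.

Haar measures are chosen so that open pro-$p$ subgroups have volume a power of $p$. For a locally profinite set $U$ with a conjugation action, $\Hb(U)$ denotes the coinvariants of $C_c^\infty(U)$.

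We put $B=\Bun_G$ and $B_r=\Bun_{G_{F_r}}$, and we write $i_b$ for the inclusion of a stratum of $B$. Let $V=r_\mu$. Its Hecke functor $T_V$ is a direct summand of the Hecke functor of the induced representation of ${}^LG$, and it carries an action of $W_E$. We orient the Hecke correspondence so that
\begin{equation}\label{eq:hecke}
R\Gamma_c(\Sht_{G,b,\mu,K},\cS_\mu)=i_b^*T_{V^\vee}i_{1!}\,\text{c-Ind}_K^{G(F)}\mathbf 1,\qquad R\Gamma(G,b,\mu)[\rho]=i_1^*T_Vi_{b*}\rho ;
\end{equation}
see \cite[\S IX.3]{FS} and \cite[\S6]{HKW}. The same Hecke functors are used to define parameters. With the opposite orientation, $r_\mu$ is replaced by its dual throughout.

\section{Preparations on commuting pairs}\label{sec:prep}

\subsection{The stack of commuting pairs}
For a perfectoid space $T$ over $k$, the Fargues--Fontaine curves for $F$ and $F_r$ are the quotients $Y_T/\phi^{\mathbb Z}$ and $Y_T/\phi^{r\mathbb Z}$ of the same space. Let $\cZ$ be the stack of triples $(\cE,\Psi,\Phi)$, where $\cE$ is a $G$-bundle on $Y_T$ and
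\[\Psi:\phi^*\cE\xrightarrow{\sim}\cE,\qquad\Phi:\phi^{r*}\cE\xrightarrow{\sim}\cE\]
commute. We write $\Psi$ and $\Phi$ as semilinear operators. Replacing $\Phi$ by $\ga=\Psi^r\Phi^{-1}$ identifies $\cZ$ with the inertia stack of $B$. On the other hand, $\cZ$ is the stack of fixed points of the automorphism $\theta=\phi^*$ of $B_r$. Let
\[j:\cZ^{\rm ss}\hookrightarrow\cZ\]
be the open substack where $(\cE,\Phi)$ is semistable.

Let $\mathfrak g_\nu$ be the slope $\nu$ part of the isocrystal $(\mathrm{Lie}\,G_{\breve F},b\sigma)$. Let $U_b$ be the set of $\ga\in G_b(F)$ for which $\ga^{-1}(b\sigma)^r$ is basic. An element is basic exactly when its adjoint slopes vanish. Therefore
\begin{equation}\label{eq:U}
\ga\in U_b\iff\text{for every $\nu$, all eigenvalues of $\Ad\ga$ on $\mathfrak g_\nu$ have valuation $r\nu$.}
\end{equation}
In particular $U_b$ is open and closed, and its elements are compact modulo the center of $G_b(F)$. The set $U_1$ consists of all elements of $G(F)$ that are compact modulo the center.

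By \cite[\S III.5]{FS}, the stratum of $B$ indexed by $b$ is $[*/\widetilde G_b]$, where $\widetilde G_b=N\rtimes G_b(F)$. The group $N$ is connected and cohomologically smooth. It has a central filtration whose graded pieces are the Banach--Colmez spaces $\BC(\cV_\nu)$ for $\nu<0$. Here $\cV_\nu$ is the semistable bundle of slope $-\nu$ attached to $\mathfrak g_\nu$. For $\ga\in U_b$ the operator $\Ad\ga^{-1}$ is topologically nilpotent on these bundles, by \eqref{eq:U}. Hence the map
\begin{equation}\label{eq:L}
L_\ga:N\to N,\qquad n\mapsto n\,\ga^{-1}n^{-1}\ga,
\end{equation}
which induces $1-\Ad\ga^{-1}$ on the graded pieces, is an isomorphism of v-sheaves. The same holds in families over $U_b$.

\begin{prop}\label{prop:Z}
There are decompositions into open and closed substacks
\[\coprod_{\Phi}[\Jt_\Phi/J_\Phi]=\cZ^{\rm ss}=\coprod_{b\in B(G)}[U_b/G_b(F)],\]
under which $\ga\in U_b$ corresponds to the pair $(b\sigma,\ga^{-1}(b\sigma)^r)$.
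\end{prop}

\begin{proof}
The first decomposition follows from the description of the semistable locus of $B_r$ in \cite[Thm.~III.4.5]{FS}.

The class of $\Psi$ in $B(G)$ is locally constant on $\Jt_\Phi$. Indeed, its Kottwitz invariant is locally constant. Its slopes in a representation of $G_{\rm ad}$ are $1/r$ times the valuations of the eigenvalues of the norm, so they are locally constant too. Thus $\cZ^{\rm ss}$ is the disjoint union of its intersections with the inertia stacks $[\widetilde G_b/\widetilde G_b]$ of the strata. Such an intersection is open in $[\widetilde G_b/\widetilde G_b]$, and its geometric points are the conjugates of elements of $U_b$.

Finally $n\ga n^{-1}=\ga L_\ga(n)^{-1}$. So conjugation gives an isomorphism $N\times U_b\cong U_bN$, and $[U_bN/\widetilde G_b]=[U_b/G_b(F)]$.
\end{proof}

\subsection{Existence of transfers}
Let $H$ be a unimodular locally pro-$p$ group with a fixed Haar measure, acting on a locally profinite set $U$. Then $R\Gamma_c([U/H],\La)$ is the homology of $H$ with coefficients in $C_c^\infty(U,\La)$; see \cite[\S4.2]{HKW}. Hence Proposition \ref{prop:Z} gives an isomorphism
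\begin{equation}\label{eq:N}
\cN=(\cN_b)_b:\ \bigoplus_\Phi\Hb(\Jt_\Phi)=H^0_c(\cZ^{\rm ss},\La)=\bigoplus_b\Hb(U_b).
\end{equation}

\begin{cor}\label{cor:transfer}
The isomorphism $\cN$ is defined over $\mathbb Z[1/p]$. Over $\Ql$, every representative of $\cN_b\tilde f$ is a $b$-transfer of $\tilde f$. Every $h\in C_c^\infty(U_1)$ has a lift.
\end{cor}

\begin{proof}
We may base change to $C$, which does not affect \eqref{eq:N}. The fiber product $P=\Jt_\Phi\times_\cZ U_b$ is a $G_b(F)$-torsor over an open and closed subset of $\Jt_\Phi$, and a $J_\Phi$-torsor over an open and closed subset of $U_b$. So $P$ is a locally profinite set. Integration along the two fibrations identifies the corresponding summands in \eqref{eq:N} with $C_c^\infty(P)_{J_\Phi\times G_b(F)}$. This description of $\cN$ makes sense over $\mathbb Z[1/p]$.

If $\tilde f$ and $f$ come from the same function on $P$, then $TO_\Psi(\tilde f)$ and $O_\ga(f)$ both equal its integral over one orbit of $J_\Phi\times G_b(F)$. This proves the second assertion. For the third, take a representative of $\cN^{-1}(h)$ supported on conjugates of $\sigma$.
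\end{proof}

\subsection{The vanishing property}
\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Write $J_\Phi=\mathbf J(F_r)$, and let $\ga$ be the norm of $\Psi$. Then $\Psi$ acts $\sigma$-semilinearly on $\mathbf J$, and its $r$-th power is conjugation by $\ga$. So $\Psi$ descends the connected centralizer $I$ of $\ga$ to $F$.

Choose an elliptic maximal $F$-torus $T$ of $I$. It contains $\ga$, and its split part $A$ is central in $I$. A generic cocharacter of $A$ defines a parabolic subgroup $\mathbf P=\mathbf M\mathbf U$ of $\mathbf J$, where $\mathbf M\supset I$ is the centralizer of $A$. Both $\mathbf P$ and $\mathbf M$ are stable under $\Psi$.

We claim that no element of $\mathbf P(F_r)\Psi$ is conjugate to $\sigma$. Otherwise, after conjugating all the data by $G(\breve F)$, we have $\sigma\in\mathbf P(F_r)\Psi$. Then $\mathbf P_{\breve F}$ descends to an $F$-parabolic subgroup of $G$. Let $M_0$ be its Levi quotient. The embedding $T_{\breve F}\to M_{0,\breve F}$ is $\sigma$-equivariant up to an inner automorphism, so its conjugacy class is defined over $F$. It maps $A$ into the center. Thus $T$ embeds in the quasi-split inner form of $M_0$ by \cite[Cor.~2.2]{Ko82}, and it is elliptic there. An elliptic maximal torus transfers to every inner form \cite[\S10]{Ko86b}. Lifting $M_0$ to a Levi subgroup of $G$, we find a geometric conjugate of $\ga$ in $G(F)$. This is a contradiction, and the claim follows.

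Fix $x\in J_\Phi$ and put $f(g)=\tilde h(x^{-1}g\Psi x)$. By the claim, the function
\[f^{\mathbf P}(m)=\int_{\mathbf U(F_r)}f(mu)\,du\]
on $\mathbf M(F_r)$ is zero. The Bernstein center is compatible with parabolic induction \cite{BD84}. So there is an element $z_{\mathbf M}$ of the Bernstein center of $\mathbf M(F_r)$ such that $(z*f)^{\mathbf P}=z_{\mathbf M}*f^{\mathbf P}=0$. Since $z$ commutes with translations, we obtain
\[\int_{\mathbf U(F_r)}(z*\tilde h)(x^{-1}mu\Psi x)\,du=0\qquad\text{for all }x\in J_\Phi,\ m\in\mathbf M(F_r).\]
If $\Psi'$ is $\mathbf M(F_r)$-conjugate to $\Psi$, its norm has no fixed vector in $\mathrm{Lie}\,\mathbf U$. So $u\mapsto u^{-1}\Psi'u$ is a bijection from $\mathbf U(F_r)$ onto $\mathbf U(F_r)\Psi'$ with constant Jacobian. By the Iwasawa decomposition, $TO_\Psi(z*\tilde h)$ is therefore an integral of the expressions just shown to vanish.
\end{proof}

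\section{Local terms on $\Bun_G$}\label{sec:local}

\subsection{Traces of kernels}\label{sec:traces}
We use the symmetric monoidal $2$-category of kernels \cite[\S4.1]{HM}. A morphism $X\to X'$ is an object of $D(X\times X')$, and we denote it by the functor that it induces. For an endomorphism $\alpha$ of $X$ put
\[\Tr(\alpha)=H^0_c(X,\Delta^*\alpha).\]
Exchanging two factors gives the cyclic symmetry $\Tr(\alpha\beta)\cong\Tr(\beta\alpha)$. For an automorphism $g$ of $X$ we have $\Tr(g_!)=H^0_c(X^g,\La)$, where $X^g$ classifies pairs $(x,\,gx\xrightarrow{\sim}x)$. In particular
\[\Tr(\mathrm{id}_B)=H^0_c(\cZ,\La)=\Tr(\theta_!).\]

Suppose that a morphism $R$ has a left adjoint $L$, and let $t:\alpha R\to R\beta$ be a $2$-morphism. The unit, $t$, the cyclic symmetry and the counit give a map
\begin{equation}\label{eq:bracket}
[R,t]:\Tr(\alpha)\to\Tr(\alpha RL)\to\Tr(R\beta L)\cong\Tr(\beta LR)\to\Tr(\beta).
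\end{equation}
We omit $t$ when it is the evident one. This construction respects composition, in the sense that $[RR']=[R']\circ[R]$; see \cite{PS13}.

If $A\in D(X)$ is universally locally acyclic (ULA) over $*$, then the morphism $A:*\to X$ has the Verdier dual $\bbD A$ as left adjoint \cite[\S IV.2]{FS}. For $t:g_!A\to A$ we obtain the characteristic class
\[\cc(A,t)=[A,t]:H^0_c(X^g,\La)\to\La.\]
We use the following facts from \cite[\S\S4.3--4.4]{HKW}. The characteristic class commutes with restriction to open substacks and with pushforward from closed substacks. On $[*/H]$ it is the trace distribution of the admissible complex $A$, twisted by $t$.

\subsection{A contraction lemma}
The next lemma refines \cite[Thm.~IV.5.3]{FS}, and its proof is similar.

\begin{lem}\label{lem:annulus}
For $i=1,2$ let $Q_i$ be a spatial diamond that is proper and of finite $\mathrm{dim.trg}$ over $\Spd k((t_i))$, and let $A_i\in D(Q_i)$. On $Q_1\times Q_2$ consider the continuous function
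\[\la_0=\log\big(\log|t_1|/\log|t_2|\big),\]
computed at rank one generalizations. For every nonempty open interval $I$, the restriction map
\[R\Gamma(Q_1\times Q_2,A_1\boxtimes A_2)\to R\Gamma(\la_0^{-1}(I),A_1\boxtimes A_2)\]
is an isomorphism.
\end{lem}

\begin{proof}
By proper base change and the projection formula we may assume that $Q_i=\Spd k((t_i))$. Then $Q_1\times Q_2$ is a punctured open disc over $k((t_2))$. Both sides are limits over closed annuli, so it suffices to show that restriction from a closed annulus to a smaller one is an isomorphism.

The cohomology of a closed annulus commutes with colimits. So we may assume that $A_i$ is the pushforward of $\La$ from a finite separable extension of $k((t_i))$. Such an extension is again a field of Laurent series over $k$, and we are reduced to $A_i=\La$. In that case the geometric cohomology of every closed annulus is $\La\oplus\La(-1)[-1]$, compatibly with restriction.
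\end{proof}

Fix $b$, and let $M$ be the chart denoted $\widetilde{\cM}_b$ in \cite[\S V.3]{FS}. It has an origin $0$ and an action of $G_b(F)$, which is trivial on the center of $G(F)$. We recall two facts from \cite[V.3.5--V.3.7]{FS} and the proofs of \cite[V.3.6, V.4.2]{FS}.
\begin{itemize}
\item[(M1)] The map $M\to*$ is partially proper and cohomologically smooth, and $M^\circ=M\setminus0$ is a spatial diamond. The map $[M/G_b(F)]\to B$ is representable and cohomologically smooth, and the preimage of the stratum $b$ is the origin.
\item[(M2)] For $T$ affinoid perfectoid, the origin of $T\times M$ fills in exactly one of the two ends of $T\times M^\circ$. Let $a=(n\nu_b)(\varpi)$, where $\nu_b$ is the Newton cocharacter and $n>0$ is sufficiently divisible. Then large powers of $a$ move any quasicompact subset of $T\times M$ into any neighborhood of the origin.
\end{itemize}
To check the direction in (M2), note that $M$ is an iterated extension of the spaces $\BC(\cV_\nu[1])$ with $\nu>0$, on which $a$ acts by $\varpi^{n\nu}$.

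Let $\ga\in U_b$. It normalizes arbitrarily small open pro-$p$ subgroups $K$ of $G_b(F)$. Fix one with $K\ga\subset U_b$. Then $\ga$ acts on $X=[M/K]$. Let $i:[*/K]\to X$ be the origin, which we also denote by $0$, and let $X^\circ$ be its complement.

\begin{prop}\label{prop:contraction}
We have $X^\ga=[K\ga/K]$. If $A\in D(X)$ is ULA and $i^!A=0$, then $\cc(A,t)$ vanishes on the characteristic function $1_{K\ga}$, for every $t:\ga_!A\to A$.
\end{prop}

\begin{proof}
\emph{Step 1: a distance function.} By \cite[Prop.~11.24]{Sch17} there is a universally open quasi-pro-\'etale surjection $Q\to M^\circ$ with $Q$ strictly totally disconnected. A pseudo-uniformizer of $Q$ defines a function $\la_0$ on $Q\times Q$ as in Lemma \ref{lem:annulus}. It is a cocycle: $\la_0(x,y)+\la_0(y,z)=\la_0(x,z)$.

Let $e(x)$ be the maximum of $\la_0$ on the fiber over $x$ of the first projection $Q\times_{X^\circ}Q\to Q$. This projection is open and quasicompact, so $e$ is continuous. The cocycle $\la_0(x,y)-e(x)+e(y)$ vanishes on $Q\times_{X^\circ}Q$. It therefore descends to a continuous cocycle $\la$ on $X^\circ\times X^\circ$. By (M2), after possibly changing the sign of $\la$,
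\begin{equation}\label{eq:open}
\{\la<c\}\cup(X^\circ\times0)\ \text{ is open in }X^\circ\times X\text{ for every }c\in\mathbb R.
\end{equation}

By \eqref{eq:U}, some positive power of $\ga$ is the product of a positive power of $a$, an element of $K$ and a central element of $G(F)$. So (M2) gives an $m>0$ such that $\la(x,\ga^mx)\le-1$ for all $x$. Replace $\la$ by
\[\frac1m\sum_{s=0}^{m-1}\la(\ga^sx,\ga^sy).\]
This changes $\la$ by a continuous coboundary, so \eqref{eq:open} still holds. Now $\la(x,\ga x)\le c$ for all $x$, where $c=-1/m$. Since $\la(x,x)=0$, there is no fixed point in $X^\circ$. This proves the first assertion.

\emph{Step 2: a cone.} Put
\[\mathcal C=\{\la\le c\}\cup(X\times0)\subset X\times X.\]
It is closed, by \eqref{eq:open} and the antisymmetry of $\la$. It contains the image of the graph $\Gamma=(1,\ga):X\to X\times X$, and it meets the diagonal only at the origin. We claim that
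\begin{equation}\label{eq:cone}
R\Gamma_{\mathcal C}(X\times X,\bbD A\boxtimes A)=0.
\end{equation}
As $A$ is ULA, we have $\bbD A\boxtimes A=R\mathcal Hom(p_1^*A,p_2^!A)$. Its $!$-restriction to $X\times0$ is $R\mathcal Hom(p_1^*A,p_2^!i^!A)=0$. By excision it remains to show that $\bbD A\boxtimes A$ has the same cohomology on $X^\circ\times X^\circ$ as on $\{\la>c\}$.

Since $M^\circ$ is partially proper, $Q\to X^\circ$ extends to the canonical compactification of $Q$. By v-descent we may replace the two factors $X^\circ$ by terms $Q_1,Q_2$ of the \v Cech nerve of this cover. These are canonical compactifications of strictly totally disconnected spaces, and they satisfy the hypotheses of Lemma \ref{lem:annulus}. On $Q_1\times Q_2$, the function $\la$ is the sum of $\pm\la_0$ and a continuous function on the profinite set $\pi_0(Q_1)\times\pi_0(Q_2)$. Approximate the latter from below by an increasing sequence of locally constant functions. This writes $\{\la>c\}$ as an increasing union of open sets, each of which is a finite disjoint union of sets treated in Lemma \ref{lem:annulus}. Each has the same cohomology as $Q_1\times Q_2$. This proves \eqref{eq:cone}.

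\emph{Step 3.} The graph $\Gamma$ is proper, because $K$ is compact. The unit and $t$ give a map $u:\Gamma_*\La\to\bbD A\boxtimes A$. By definition, $\cc(A,t)$ is $H^0_c(\Delta^*u)$ followed by the counit. By \eqref{eq:cone}, the composite of $u$ with $\La_{\mathcal C}\to\Gamma_*\La$ is zero. We have $\Delta^*\La_{\mathcal C}=i_*\La$, and the image of
\[H^0_c([*/K],\La)\to H^0_c([K\ga/K],\La)\]
is spanned by $1_{K\ga}$. Hence $\cc(A,t)(1_{K\ga})=0$.
\end{proof}

\subsection{Characteristic classes on $\cZ^{\rm ss}$}
Keep the notation above, and let $f:X\to B$ be the natural map. We have $f\ga\cong f$. The induced map $f':[K\ga/K]\to\cZ$ is \'etale, by Proposition \ref{prop:Z}.

\begin{lem}\label{lem:index}
The map $[f^*]:H^0_c([K\ga/K],\La)\to H^0_c(\cZ,\La)$ is pushforward along $f'$.
\end{lem}

\begin{proof}
The left adjoint of $f^*$ is $f_!(-\otimes f^!\La)$. The counit is the trace map of $f$. The unit is given by the cycle class of the diagonal of $X\times_BX$, viewed as a section of the second projection.

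Let $f'':\cZ\times_BX\to\cZ$ be the projection. Unwinding \eqref{eq:bracket}, we see that $[f^*]$ is induced by a map of sheaves
\[f'_!\La\to f''_!f''^!\La\to\La\]
on $\cZ$, whose first arrow is a pullback of this cycle class. We must show that on stalks it is the sum over the fiber of $f'$.

Cycle classes and trace maps commute with base change. Over a geometric point $(\cE,g)$ of $\cZ$, the fiber $X_\cE$ classifies pairs $(x,\iota:\cE\cong f(x))$. It has the automorphism $\beta(x,\iota)=(\ga x,\ga\iota g^{-1})$, whose fixed points form the fiber of $f'$. The coefficient of a fixed point is obtained by pulling back the class of the diagonal along $(1,\beta^{-1})$, and applying the trace map to the part supported at that point.

After conjugating $g$, and changing $\ga$ within $K\ga$, we may assume that $g=\ga$ and that the fixed point is $1\in X_\cE=K\backslash\widetilde G_b$. Its connected component is $N$, on which $\beta$ is conjugation by $\ga$. The class of the diagonal of $N$ is the pullback of the class of the identity under $(x,y)\mapsto xy^{-1}$. So the coefficient is the scalar by which the map $L_\ga$ of \eqref{eq:L} acts on the top compactly supported cohomology of $N$, which is free of rank one. It is the product of the scalars by which $1-\Ad\ga^{-1}$ acts for the spaces $\BC(\cV_\nu)$.

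Write $\cV_\nu=\cO(s/n)^m$ with $s/n$ in lowest terms, so that its automorphism group is $\mathrm{GL}_m$ of a division algebra. This group acts on the top cohomology by a character, which factors through the reduced norm. The reduced norm of $1-\Ad\ga^{-1}$ is a unit, since $\Ad\ga^{-1}$ is topologically nilpotent. Every unit is the reduced norm of some $\mathrm{diag}(u,1,\dots,1)$ with $u\in\cO_{F_n}^\times$. It therefore suffices to show that $u$ acts trivially on the top cohomology of $\BC(\cO(s/n))$.

This space is $\BC(\cO(s))$ for the curve attached to $F_n$. It is an iterated extension of affine lines and of $\BC(\cO(1))$, compatibly with $u$. On the affine lines $u$ acts linearly. On $\BC(\cO(1))=\Spd k[[t^{1/p^\infty}]]$ it acts through an automorphism of $k[[t]]$; see \cite[\S II.2]{FS}. In both cases it preserves the trace map. So every coefficient equals $1$.
\end{proof}

\begin{thm}\label{thm:local-terms}
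Let $\rho$ be a smooth representation of $G_b(F)$ over $\La$ whose invariants under each open pro-$p$ subgroup are finite free. Then $i_{b*}\rho$ is ULA, and for every $\La$-valued $\tilde f\in\Ht$,
\[\cc(i_{b*}\rho)(j_!\tilde f)=\tr\rho(\cN_b\tilde f).\]
\end{thm}

\begin{proof}
The sheaf $i_{b*}\rho$ is the Verdier dual of the extension by zero of an admissible complex. So it is ULA by \cite[Thm.~V.7.1]{FS}.

By \eqref{eq:N}, it suffices to evaluate both sides on the functions $1_{K\ga}$, where $b'\in B(G)$, $\ga\in U_{b'}$, and $K\subset G_{b'}(F)$ is as above. Let $f:X\to B$ be the corresponding chart at $b'$. By Lemma \ref{lem:index}, the left hand side equals $\cc(A)(1_{K\ga})$, where $A=f^*i_{b*}\rho$.

Now apply smooth base change and (M1). If $b'\ne b$, then $A$ is a $*$-pushforward from $X^\circ$. So $i^!A=0$, and we get zero by Proposition \ref{prop:contraction}. If $b'=b$, then $A=i_*\rho$, and we get $\tr\rho(1_{K\ga})$ by \S\ref{sec:traces}.
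\end{proof}

\section{Shintani descent for excursion operators}\label{sec:descent}

\subsection{Commuting pairs with legs}
Let $S=\Spd C\times\Spd C$. A map $T\to S$ defines two degree one divisors $x_1,x_2$ on $Y_T$. For a divisor $x$ write $x[n]=(\phi^n)^*x$. We consider two stacks over $S$.
\begin{itemize}
\item The stack $\cM$ classifies $(\cE,\Psi)\in B$ together with an automorphism $\ga$ of $\cE$ that commutes with $\Psi$. The automorphism is defined away from the divisors $x_i[n]$, $n\in\mathbb Z$, and is meromorphic along them.
\item The stack $\cM_r$ classifies $(\cE,\Phi)\in B_r$ together with an isomorphism $\Psi:\phi^*\cE\dashrightarrow\cE$ that commutes with $\Phi$. The isomorphism is defined away from the divisors $x_i[rn]$, $n\in\mathbb Z$, and is meromorphic along them.
\end{itemize}
These are the pullbacks of the two-legged Hecke stacks of $B$ and $B_r$ along the diagonal and the graph of $\theta$. Each carries the Satake sheaf $\cS$ of $V\boxtimes V^\vee$, pulled back from the local Hecke stack.

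The kernel of $T_{V\boxtimes V^\vee}$ is obtained by applying a Hecke functor for $G\times G$ to $\Delta_!\La$. By \cite[Cor.~IX.2.3]{FS}, it is pulled back from $B\times B\times[*/W_E^2]$. The analogous statement holds for $B_r$. Hence the degree zero compactly supported direct images of $\cS$ on $S$ are constant sheaves. We call their values $H$ and $H_r$. The element $(\tau,1)$ acts on both, and we denote its action by $\tau$.

Over the diagonal of $S$, the maps $\mathbf 1\to V\otimes V^\vee\to\mathbf 1$ induce creation and annihilation maps
\[H^0_c(\cZ,\La)\xrightarrow{\ \mathrm{cr}\ }H\xrightarrow{\ \mathrm{an}\ }H^0_c(\cZ,\La),\qquad H^0_c(\cZ,\La)\xrightarrow{\ \mathrm{cr}_r\ }H_r\xrightarrow{\ \mathrm{an}_r\ }H^0_c(\cZ,\La).\]
Put $Z_\tau=\mathrm{an}_r\circ\tau\circ\mathrm{cr}_r$.

\begin{lem}\label{lem:excursion}
For $\tilde f\in\Ht$ we have $Z_\tau(j_!\tilde f)=j_!(z_\tau*\tilde f)$.
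\end{lem}

\begin{proof}
Creation, $(\tau,1)$ and annihilation compose to an endomorphism of the identity kernel on $B_r\times B_r$, and $Z_\tau$ is its effect on $\Tr(\theta_!)$. On the open substack $[*/J_\Phi]^2$ this kernel is the bimodule $C_c^\infty(J_\Phi,\La)$. An endomorphism of this bimodule is convolution by an element of the Bernstein center. The element at hand acts on representations as the excursion operator of the function $\varphi\mapsto\tr(r_\mu\circ\varphi(\tau))$. So it is $z_\tau$, by \cite[\S IX.4 and Thm.~IX.7.2]{FS}. The lemma follows by extending by zero from the semistable locus.
\end{proof}

Let $S'\subset S$ be the open locus where $x_1$ is disjoint from $x_2[n]$ for all $n\ne0$. It contains the diagonal. Let $S^\circ\subset S'$ be the nonempty open locus where this holds for $n=0$ too. By a \emph{lattice} at a divisor we mean the completion of a bundle along it. Lattices can be changed by Beauville--Laszlo gluing.

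Over $S^\circ$, define an automorphism $\varrho$ of $\cM$ as follows. Replace the lattice of $\cE$ at every $x_1[n]$ by its image under $\ga$, and keep $\Psi$ and $\ga$. The local Hecke data before and after are identified by $\ga$ at $x_1$, and by the identity at $x_2$. Thus $\varrho$ acts on $\cS$.

\begin{lem}\label{lem:rotation}
The action of $\varrho$ on cohomology over $S^\circ$ is given by an automorphism of $H$, and
\[[T_V,\tau]=(-1)^d\,\mathrm{an}\circ\varrho\circ\tau\circ\mathrm{cr}\]
as endomorphisms of $\Tr(\mathrm{id}_B)=H^0_c(\cZ,\La)$.
\end{lem}

\begin{proof}
The left adjoint of $T_V$ is $T_{V^\vee}$. The unit and counit come from $\mathbf 1\to V\otimes V^\vee$ and $V^\vee\otimes V\to\mathbf 1$. By \eqref{eq:bracket}, we get $[T_V,\tau]=\mathrm{an}\circ\varrho'\circ\tau\circ\mathrm{cr}$, where $\varrho'$ is the composite
\[H\cong\Tr(T_VT_{V^\vee})\cong\Tr(T_{V^\vee}T_V)\cong H.\]
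Here the outer maps are the fusion isomorphisms and the middle one is the cyclic symmetry. All three are defined over the whole of $S$, with $V$ placed at $x_1$ and $V^\vee$ at $x_2$. Since $S$ is connected, we may compute $\varrho'$ over $S^\circ$.

The trace of $T_VT_{V^\vee}$ is computed on the stack of diagrams
\[\cE_0\overset{\alpha}{\dashrightarrow}\cE_1\overset{\beta}{\dashrightarrow}\cE_0\]
on the curve, where $\alpha$ is a modification at $x_2$ and $\beta$ is a modification at $x_1$. Over $S^\circ$, the first fusion isomorphism identifies this diagram with the point $(\cE_0,\beta\alpha)$ of $\cM$. After the cyclic symmetry, the second identifies it with $(\cE_1,\alpha\beta)$. Transporting by $\beta$, we see that $(\cE_1,\alpha\beta)=\varrho(\cE_0,\beta\alpha)$, with the stated identifications of local Hecke data.

On the sheaves, the cyclic symmetry exchanges $\cS_V$ and $\cS_{V^\vee}$ by the Koszul rule. The commutativity constraint of the Satake category differs from this by the sign $(-1)^{d\cdot d}$; see \cite[\S VI.9]{FS}. Hence $\varrho'=(-1)^d\varrho$.
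\end{proof}

\subsection{Moving the poles}
\begin{prop}\label{prop:swap}
There is an isomorphism $\mathsf D:\cM_r|_{S'}\to\cM|_{S'}$ with the following properties.
\begin{enumerate}
\item It commutes with the maps to the local Hecke stack. It is the identity on the substack $\cZ\times S'$ where there are no poles.
\item Over $S^\circ$, its pullback by $(\tau,1)$ is $\varrho^{-1}\circ\mathsf D$, compatibly with the maps to the local Hecke stack.
\end{enumerate}
\end{prop}

\begin{proof}
Over $S'$ the divisors $D_n=x_1[n]+x_2[n]$ are pairwise disjoint and form a locally finite family. The divisor $D_0$ maps isomorphically onto its image in both curves. So the local Hecke stacks for $F$ and $F_r$ are the same, with the same Satake sheaves. They classify pairs of lattices at $D_0$.

Let $(\cE,\Phi,\Psi)$ be a point of $\cM_r$. Let $\Xi_n$ be the lattice of $\cE$ at $D_n$, and put $\ga=\Psi^r\Phi^{-1}$. We have $\Phi\,\Xi_{n-r}=\Xi_n$ for all $n$. Since $\Psi$ has a pole at $D_n$ only when $r\mid n$, it follows that
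\begin{equation}\label{eq:lattices}
\Psi\,\Xi_{n-1}=\begin{cases}\Xi_n&\text{if }r\nmid n,\\ \Psi^r\,\Xi_{n-r}=\ga\,\Xi_n&\text{if }r\mid n.\end{cases}
\end{equation}
Let $\cE'$ be the modification of $\cE$ with lattices
\[\Xi'_n=\ga^{\lfloor n/r\rfloor}\,\Xi_n .\]
By \eqref{eq:lattices}, we have $\Psi\,\Xi'_{n-1}=\Xi'_n$ for all $n$. So $(\cE',\Psi,\ga)$ is a point of $\cM$, and this defines $\mathsf D$. The inverse is given by $\Phi=\ga^{-1}\Psi^r$ and $\Xi_n=\ga^{-\lfloor n/r\rfloor}\Xi'_n$.

The local Hecke datum on $\cM_r$ is the pair $(\Psi\,\Xi_{-1},\Xi_0)$. On $\cM$ it is $(\ga\,\Xi'_0,\Xi'_0)$. These are equal by \eqref{eq:lattices}. If there are no poles then $\cE'=\cE$. This proves (1).

For (2), recall that $\tau$ acts on $\Spd C$ through the $k$-linear automorphism $y\mapsto\tau(y)^{q^r}$ of $C^\flat$. The Galois automorphism $\tau$ preserves the ideal defining the untilt $C$. Hence pullback by $(\tau,1)$ replaces $(x_1,x_2)$ by $(x_1[r],x_2)$. So the pullback of $\mathsf D$ is the same construction, with the divisors above the first leg numbered from $x_1[r]$. It produces the lattice $\ga^{\lfloor(n-r)/r\rfloor}\Xi_n=\ga^{-1}\Xi'_n$ at $x_1[n]$, and the lattice $\Xi'_n$ at $x_2[n]$. This is $\varrho^{-1}\circ\mathsf D$.

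It remains to compare the identifications of local Hecke data at the first leg. For the pullback of $\mathsf D$, the identification is the identity at $x_1[r]$. Data at $x_1$ are carried to $x_1[r]$ by $\Phi$ on $\cM_r$, and by $\Psi^r$ on $\cM$. So at $x_1$ the identification is $\Psi^{-r}\Phi=\ga^{-1}$. This is the one attached to $\varrho^{-1}\circ\mathsf D$.
\end{proof}

\begin{thm}\label{thm:descent}
As endomorphisms of $H^0_c(\cZ,\La)$, we have $[T_V,\tau]=(-1)^dZ_\tau$.
\end{thm}

\begin{proof}
We first note that $S'$ is connected. For a finite Galois extension $E'/\breve F$, the space $\Spd E'\times\Spd C$ is a quotient of a punctured open disc over $C^\flat$. The locus that we remove pulls back to a closed set of classical points, and such a set does not disconnect the disc. Thus $S'$ is an inverse limit of connected finite \'etale Galois covers of a connected space, and so it is connected.

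It follows that $\mathsf D$ induces a single isomorphism $H_r\to H$, which can be computed at any point of $S'$. Computing on the diagonal, Proposition \ref{prop:swap}(1) gives $\mathsf D\circ\mathrm{cr}_r=\mathrm{cr}$ and $\mathrm{an}\circ\mathsf D=\mathrm{an}_r$. Computing on $S^\circ$, Proposition \ref{prop:swap}(2) gives $\tau\mathsf D\tau^{-1}=\varrho^{-1}\mathsf D$, that is, $\mathsf D\tau=\varrho\tau\mathsf D$. Therefore
\[Z_\tau=\mathrm{an}\circ\mathsf D\circ\tau\circ\mathrm{cr}_r=\mathrm{an}\circ\varrho\circ\tau\circ\mathrm{cr},\]
and we conclude by Lemma \ref{lem:rotation}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Torsion coefficients}
\begin{prop}\label{prop:torsion}
Let $\rho$ be as in Theorem \ref{thm:local-terms}. Let $\tilde h\in\Ht$ be $\La$-valued and supported on conjugates of $\sigma$, and let $h$ represent $\cN_1\tilde h$. Then
\[\tr\big(\tau\times h\mid i_1^*T_Vi_{b*}\rho\big)=(-1)^d\tr\rho\big(\cN_b(z_\tau*\tilde h)\big).\]
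\end{prop}

\begin{proof}
Put $\cF=i_{b*}\rho$. The class $j_!\tilde h$ is the extension by zero of the class of $h$ from the inertia stack of the open stratum $[*/G(F)]$. By \S\ref{sec:traces}, the left hand side is therefore
\[\cc(T_V\cF,\tau)(j_!\tilde h)=\cc(\cF)\big([T_V,\tau]\,j_!\tilde h\big).\]
By Theorem \ref{thm:descent} and Lemma \ref{lem:excursion}, this equals $(-1)^d\cc(\cF)(j_!(z_\tau*\tilde h))$. Now apply Theorem \ref{thm:local-terms}.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:main}}
Characters of finite length representations are locally integrable. So the two sides of the theorem depend on $h$ and $f_b$ only through the orbital integrals in Definition \ref{def:transfer}. By linearity and Corollary \ref{cor:transfer}, we may assume that $\tilde h$ has values in the ring of integers $\cO$ of $\mathbb Q_\ell(\sqrt q)$, and that $h$ and $f_b$ represent $\cN_1\tilde h$ and $\cN_b(z_\tau*\tilde h)$ over $\cO$. Here we use that Hecke and excursion operators are defined over $\cO$ and commute with change of coefficients \cite[Ch.~IX]{FS}.

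Choose an open pro-$p$ subgroup $K\subset G(F)$ under which $h$ is bi-invariant. By \cite[\S IX.3]{FS}, the complex $R\Gamma_c(\Sht_{G,b,\mu,K},\cS_\mu)$ is a compact object in the derived category of smooth representations of $G_b(F)$ over $\cO$. So it is represented by a bounded complex of finitely generated projective representations. By \eqref{eq:hecke}, the operator $\tau\times h$ is induced by an endomorphism of this complex. The alternating sum of its Hattori--Stallings traces is a function $\psi\in C_c^\infty(G_b(F),\cO)$ such that
\[\tr\big(\tau\times h\mid R\Gamma(G,b,\mu)[\rho]\big)=\tr\rho(\psi).\]
This holds both for admissible $\rho$ over $\Ql$ and for $\rho$ as in Theorem \ref{thm:local-terms}.

Put $\psi'=\psi-(-1)^df_b$. We must show that $\tr\rho(\psi')=0$ for every finite length $\rho$ over $\Ql$. If $\rho$ is integral, it has an admissible invariant lattice over the ring of integers of a finite extension of $\mathbb Q_\ell$. Applying Proposition \ref{prop:torsion} to the reductions of this lattice modulo all powers of $\ell$, we get $\tr\rho(\psi')=0$.

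For general $\rho$ we argue as in \cite[\S6]{HKW}. By \cite{Dat05}, the Grothendieck group of $G_b(F)$ is generated by parabolically induced representations $\mathrm{Ind}(\rho_0\otimes\chi)$, where $\rho_0$ is an integral representation of a Levi subgroup and $\chi$ is an unramified character. The trace of $\psi'$ on $\mathrm{Ind}(\rho_0\otimes\chi)$ is a regular function of $\chi$. It vanishes when $\chi$ has unit values, because the induced representation is then integral. Such characters are Zariski dense, so the trace vanishes identically. This proves Theorem \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:averaging}]
By Theorem \ref{thm:main}, the left hand side is $(-1)^d\tilde\xi(z_\tau*\tilde h)$. By hypothesis this equals $(-1)^d\tr(r_\mu\circ\varphi'(\tau))\,\tilde\xi(\tilde h)$. Finally $\tilde\xi(\tilde h)=\tr\xi_1(h)$, because $\tilde h$ is a lift of $h$.
\end{proof}

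\end{document}
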